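\documentclass[10pt]{amsart}
\usepackage[left=2.8cm,right=2.8cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myprop}[mythm]{Proposition}
\theoremstyle{definition}
\newtheorem{mydefn}[mythm]{Definition}
\theoremstyle{remark}
\newtheorem{mypara}[mythm]{}
\numberwithin{equation}{mythm}

\newcommand{\bb}{\mathbb}
\newcommand{\ca}{\mathcal}
\newcommand{\fet}{\mathrm{F\acute{E}t}}
\newcommand{\rg}{\mathrm{R}\Gamma}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ke}{\mathrm{Ker}}
\newcommand{\orb}{\mathrm{Orb}}
\newcommand{\wt}{\widetilde}

\title{Rigid Analytic Realization of Arithmetic Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
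For any connected projective scheme $Z$ over a finite field of characteristic $p$, we construct a smooth proper rigid analytic variety over $\bb{C}_p$ whose \'etale fundamental group is the full arithmetic fundamental group of $Z$. If quotient singularities are allowed, the cohomology of all finite local systems on $Z$ is also reproduced up to any given degree. The variety is the orbit space of a contraction built from a lift of Frobenius, and its fundamental group is computed by tilting. In dimension two, the method gives a $p$-adic analogue of Inoue's surfaces, whose fundamental group involves the absolute Galois group of a local function field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{mypara}
Faltings' approach to $p$-adic Hodge theory \cite{Fal02} rests on a finiteness principle: almost coherence is preserved by proper direct images. Abbes-Gros \cite{AG24} proved the version needed for the relative comparison theorem for projective morphisms, He \cite{He22} extended it to proper morphisms, and Zavyalov \cite{Zav21} developed the theory for formal schemes. What the method uses is properness rather than algebraicity, as the following theorem shows.
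\end{mypara}

\begin{mythm}[{Scholze \cite[5.1]{Sch13}}]\label{thm:scholze}
Let $X$ be a smooth proper rigid space over $C=\bb{C}_p$, and let $\bb{L}$ be an $\bb{F}_p$-local system on $X$. Then, for any $i\in\bb{N}$, the group $H^i(X,\bb{L})$ is finite, and the map $H^i(X,\bb{L})\otimes\ca{O}_C/p\to H^i(X,\bb{L}\otimes\ca{O}_X^+/p)$ is an almost isomorphism.
\end{mythm}

\begin{mypara}
When $X$ is algebraic, this finiteness has a second explanation: $X$ has the \'etale homotopy type of a compact complex manifold. For general $X$, one would like to know what topology lies behind \ref{thm:scholze}, starting with the fundamental group. This group is expected to be topologically finitely generated, and Achinger-H\"ubner-Lara-Stix \cite{AHLS26} have proved this for its tame quotient.

Little is known about which groups occur. The familiar non-algebraic examples, such as tori, Hopf varieties and Kodaira surfaces (see \cite{Uen87,PZ26}), imitate complex manifolds and have the same \'etale fundamental groups as their complex models. Weinstein \cite{Wei17} realized the absolute Galois group of $\bb{Q}_p$ as a fundamental group over $C$, but his space is a diamond and not a rigid space. We show that smooth proper rigid spaces over $C$ carry the arithmetic fundamental groups of all projective varieties over finite fields of characteristic $p$.
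\end{mypara}

\begin{mythm}[see \ref{thm:main}]\label{thm:intro-main}
Let $Z$ be a connected projective scheme over a finite field of characteristic $p$.
\begin{enumerate}
\item There is a connected smooth proper rigid space $X$ over $C$ such that $\pi_1(X)\cong\pi_1(Z)$.
\item Given $r\in\bb{N}$, one can take $X$ to be a resolution of a proper rigid space $Y$ with quotient singularities such that $\pi_1(Y)\cong\pi_1(Z)$ and
\begin{align*}
H^i(Y,\bb{L})\cong H^i(Z,\bb{L})
\end{align*}
for any $i\leq r$ and any finite $\pi_1(Z)$-module $\bb{L}$.
\end{enumerate}
Both $X$ and $Y$ are defined over a finite extension of $\bb{Q}_p$ depending only on $p$.
\end{mythm}

The base field of $X$ is algebraically closed, whereas $\pi_1(Z)$ and $H^i(Z,\bb{L})$ are taken over the finite field. The scheme $Z$ need not be smooth or liftable to characteristic $0$, and coverings and coefficients of order divisible by $p$ are included. For a smooth curve $Z$, the group $\pi_1(X)$ is thus the Galois group of the maximal unramified extension of a global function field. In genus at least two, it even determines the scheme $Z$ \cite{Moc07}.

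The simplest instance of the construction is a surface, and it gives a local counterpart of \ref{thm:intro-main}.

\begin{mythm}[see \ref{thm:surface}]\label{thm:intro-surface}
There is a connected smooth proper rigid surface $S$ over $C$ such that $\pi_1(S)$ is a successive extension of the following groups: $\prod_{\ell\neq p}\bb{Z}_\ell^2$, the absolute Galois group of $\bb{F}_{p^2}((t))$, and a compact $p$-adic Lie group with simple Lie algebra. It is not the profinite completion of any finitely generated group.
\end{mythm}

The last assertion is reminiscent of the examples of Esnault-Srinivas-Stix \cite{ESS23} in characteristic $p$. We do not settle the question of topological finite generation: the groups in \ref{thm:intro-main} are topologically finitely presented by \cite{LSS24}.

\begin{mypara}
The proof of \ref{thm:intro-main} has three steps.
\begin{enumerate}
\item An open immersion $\psi:V\to V$ with relatively compact image has a compact attractor, and the orbits outside the attractor form a proper space. This is the mechanism behind Hopf and Kato manifolds \cite{Kat78}. If the attractor is sufficiently thin, the coverings of the orbit space are the coverings of $V$ fixed by $\psi$, see Sections \ref{sec:fixed} and \ref{sec:orbit}.
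\item A lift of Frobenius on $\bb{P}^n$ contracts a tube around $Z$. The inverse limit of the tube tilts to $Z_{C^\flat}$, as in the work of Scholze \cite{Sch12} and Xie \cite{Xie18}. By Drinfeld's lemma, the fixed coverings are those of $Z$, see Section \ref{sec:tube}.
\item These two steps do not fit together, because a lift of Frobenius is not injective. The main point is to make it injective by adding contracting directions, as in Smale's solenoid. For a supersingular elliptic curve we find these directions in the universal vector extension, see Section \ref{sec:elliptic}. The input is Coleman's description of the Hodge-Tate map \cite{Col84}; a closely related injectivity was studied by Iovita-Morrow-Zaharescu \cite{IMZ21}. We then write $\bb{P}^n$ as a finite quotient of a power of this curve, see Section \ref{sec:proof}.
\end{enumerate}
\end{mypara}

\section{Notation and Conventions}

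\begin{mypara}
We fix a prime $p$, and put $C=\bb{C}_p$, with tilt $C^\flat$. Connected spaces are non-empty. A \emph{covering} is a finite \'etale morphism, and $\fet(U)$ is the category of coverings of $U$. A \emph{local system} is a finite locally constant abelian \'etale sheaf. We write $\bb{D}$ and $\bb{B}$ for the open and closed unit discs.
\end{mypara}

\begin{mypara}
An \emph{analytic space} is a Hausdorff paracompact strictly analytic space in the sense of Berkovich, and the words ``open'' and ``compact'' refer to the Berkovich topology. We also regard it as a rigid or adic space. This changes neither its coverings nor the cohomology of local systems (\cite[1.6]{Ber93}, \cite[8.3]{Hub96}). A compact separated analytic space without boundary is proper.

A \emph{geometric pair} $(L,L^+)$ consists of a complete algebraically closed extension $L$ of $C$ and an open bounded valuation subring $L^+$ containing $\ca{O}_C$. Let $K\subseteq C$ be a finite extension of $\bb{Q}_p$, and let $\ca{X}$ be a separated $\ca{O}_K$-scheme of finite type. The generic fibre $\widehat{\ca{X}}_\eta$ of its $p$-adic completion is a compact analytic domain in $\ca{X}_K^{\an}$, and its set of $(L,L^+)$-points is $\ca{X}(L^+)$.
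\end{mypara}

\begin{mypara}\label{para:diamond}
We use the following facts on diamonds from \cite{Sch17}.
\begin{enumerate}
\item An analytic space $U$ over $C$ or $C^\flat$ has the same \'etale and finite \'etale sites as its diamond $U^\diamond$. If $U$ is compact, then $U^\diamond$ is spatial (\cite[15.6]{Sch17}).
\item For a cofiltered system of qcqs diamonds $U_i$, we have $\fet(\varprojlim U_i)=\varinjlim\fet(U_i)$. If the $U_i$ are spatial, then so is $\varprojlim U_i$, and the cohomology of a local system on it is the colimit of the cohomology at finite levels (\cite[11.22, 11.23, 14.9]{Sch17}).
\item A morphism of spatial diamonds over $\mathrm{Spd}(C)$ is an isomorphism if it is bijective on $(L,L^+)$-points for all geometric pairs (\cite[12.5]{Sch17}).
\end{enumerate}
\end{mypara}

\section{Coverings Fixed by an Endomorphism}\label{sec:fixed}
In this section, a \emph{space} is a scheme, an analytic space or a locally spatial diamond.

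\begin{mydefn}\label{defn:fixed}
Let $U$ be a space with an endomorphism $\psi$.
\begin{enumerate}
\item We denote by $\fet(U,\psi)$ the category of coverings $U'$ of $U$ equipped with an isomorphism $\alpha:\psi^*U'\to U'$. An abelian group object $\bb{L}$ of this category is called a \emph{local system on $(U,\psi)$}. Pullback followed by $\alpha$ defines an endomorphism $\psi^*$ of $\rg(U,\bb{L})$. We denote by $\rg(U,\psi;\bb{L})$ the homotopy fibre of $\psi^*-1$, and by $H^i(U,\psi;\bb{L})$ its cohomology groups.
\item An equivariant morphism $j:(V,\psi)\to(U,\psi)$ is a \emph{$\psi$-equivalence} if $j^*:\fet(U,\psi)\to\fet(V,\psi)$ is an equivalence, and if $\rg(U,\psi;\bb{L})\to\rg(V,\psi;j^*\bb{L})$ is an isomorphism for any local system $\bb{L}$ on $(U,\psi)$.
\end{enumerate}
\end{mydefn}

\begin{mylem}\label{lem:shift}
The following morphisms are $\psi$-equivalences:
\begin{enumerate}
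\item an equivariant morphism $j:V\to U$ for which there is an equivariant morphism $j':U\to V$ with $j\circ j'=\psi^a$ and $j'\circ j=\psi^a$ for some $a\in\bb{N}$;
\item the projection $\varprojlim_\psi U^\diamond\to U^\diamond$, where $U$ is a compact analytic space over $C$;
\item the inclusion $U\to\varinjlim_\psi U$, where $U$ is an analytic space and $\psi$ is an open immersion.
\end{enumerate}
\end{mylem}
\begin{proof}
We first check that $\psi:U\to U$ is a $\psi$-equivalence. The isomorphisms $\alpha$ identify the endofunctor $\psi^*$ of $\fet(U,\psi)$ with the identity. The resulting endomorphism of $H^i(U,\psi;\bb{L})$ preserves the exact sequence
\begin{align*}
0\to H^{i-1}(U,\bb{L})/(\psi^*-1)\to H^i(U,\psi;\bb{L})\to H^i(U,\bb{L})^{\psi^*=1}\to 0
\end{align*}
and is the identity on both ends. So it is bijective.

In (1), both $j\circ j'$ and $j'\circ j$ are therefore $\psi$-equivalences, and hence so is $j$. In (2), the category and the complexes attached to $(\varprojlim_\psi U^\diamond,\psi)$ are, by \ref{para:diamond}.(2), the colimits along $\psi^*$ of those attached to $(U^\diamond,\psi)$. In (3), the space $\varinjlim_\psi U$ is an increasing union of $\psi$-stable open copies of $U$, so we obtain the corresponding (derived) limits. In both cases, all transition maps are equivalences.
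\end{proof}

The next statement is the simplest case of Drinfeld's lemma.

\begin{mylem}\label{lem:drinfeld}
Let $Z$ be a projective $\bb{F}_p$-scheme, and let $\fr$ be the $C^\flat$-linear extension of its absolute Frobenius to $Z_{C^\flat}$. Then, pullback defines an equivalence $\fet(Z)\to\fet(Z_{C^\flat}^{\an},\fr)$, and an isomorphism $\rg(Z,\bb{L})\to\rg(Z_{C^\flat}^{\an},\fr;\bb{L})$ for any local system $\bb{L}$ on $Z$.
\end{mylem}
\begin{proof}
The isomorphism $\alpha$ attached to a covering of $Z$ is the inverse of its relative Frobenius. By GAGA and \cite[3.7.2]{Hub96}, we may replace $Z_{C^\flat}^{\an}$ by the scheme $Z_{C^\flat}$. Since $Z$ is proper, we may then replace $C^\flat$ by $k=\overline{\bb{F}}_p$, by \cite[X.1.8]{SGA1} and the proper base change theorem.

Let $\sigma$ be the automorphism of $Z_k$ induced by the Frobenius of $k$. The composite $\fr\circ\sigma$ is the absolute Frobenius, which acts trivially on the \'etale site. So we may replace $\fr$ by $\sigma^{-1}$. A covering $Z'$ of $Z_k$ together with an isomorphism $\sigma^*Z'\cong Z'$ is defined over some $\bb{F}_{p^d}$. The $d$-th iterate of this isomorphism is an automorphism of the model of $Z'$, of some finite order $e$. Over $\bb{F}_{p^{de}}$ we thus obtain a Galois descent datum. Morphisms descend in the same way, which proves the first assertion. The second one is the Hochschild-Serre spectral sequence of $Z_k\to Z$.
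\end{proof}

\section{Orbit Spaces of Contractions}\label{sec:orbit}
In this section, analytic spaces are over $C$ or over a finite extension of $\bb{Q}_p$.

\begin{mydefn}
A \emph{contraction} is a separated analytic space $V$ without boundary, together with an open immersion $\psi:V\to V$ whose image is relatively compact in $V$. Its \emph{attractor} is $A=\bigcap_{i\geq0}\psi^i(V)$, and its \emph{basin} is the analytic space $\Omega=\varinjlim_\psi V$. The basin contains $V$ as an open subspace, and $\psi$ extends to an automorphism of it.
\end{mydefn}

\begin{myprop}\label{prop:orbit}
Let $(V,\psi)$ be a contraction. Then, $A$ is compact, $\psi(A)=A$, and
\begin{align*}
\orb(V,\psi)=(\Omega\setminus A)/\psi^{\bb{Z}}
\end{align*}
is a proper analytic space, locally isomorphic to open subspaces of $V$. Its formation commutes with extension of the base field. There is an equivalence $\fet(\orb(V,\psi))\cong\fet(V\setminus A,\psi)$, under which $\rg(\orb(V,\psi),\bb{L})\cong\rg(V\setminus A,\psi;\bb{L})$.
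\end{myprop}
\begin{proof}
For $i\in\bb{Z}$, consider the open subset $V_i=\psi^i(V)$ of $\Omega$. The union of the $V_i$ is $\Omega$, their intersection is $A$, and the closure $\overline{V_{i+1}}$ is a compact subset of $V_i$. Hence, $A$ is compact and $\psi(A)=A$.

The open subsets $V_{-i}\setminus\overline{V_i}$ ($i\geq1$) exhaust $\Omega\setminus A$, and each is disjoint from its image under $\psi^j$ for $|j|\geq 2i$. So $\bb{Z}$ acts properly discontinuously, and hence freely, on $\Omega\setminus A$. Every orbit meets the compact set $\overline{V_1}\setminus V_2$. The quotient is therefore a compact Hausdorff analytic space, and the quotient map is a topological covering and a local isomorphism. The quotient has no boundary. It is separated because it is Hausdorff and locally separated (\cite[1.4.2]{Ber93}). Thus, it is proper. After an extension of the base field, each $V_i$ is replaced by its preimage, which gives the compatibility.

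Coverings and cohomology of the quotient are those of the pair $(\Omega\setminus A,\psi)$. As $\Omega\setminus A=\varinjlim_\psi(V\setminus A)$, we conclude by \ref{lem:shift}.(3).
\end{proof}

\begin{myprop}\label{prop:purity}
Let $(V_0,\psi_0)$ be a contraction over $C$, and let $m\geq2$. Consider the contraction $V=V_0\times\bb{D}^m$ with $\psi(v,z)=(\psi_0(v),pz)$, and let $A$ be its attractor.
\begin{enumerate}
\item If $V_0$ is smooth, then $\fet(V)\to\fet(V\setminus A)$ is an equivalence.
\item For any local system $\bb{L}$ on $(V,\psi)$, the map $H^i(V,\psi;\bb{L})\to H^i(V\setminus A,\psi;\bb{L})$ is bijective for $i\leq 2m-2$.
\end{enumerate}
\end{myprop}
\begin{proof}
The attractor is a closed subset of $H=V_0\times\{0\}$.

(1) In characteristic $0$, removing a closed analytic subset of codimension $\geq2$ from a smooth rigid space does not change its coverings. This follows from Zariski-Nagata purity and the extension theorem of L\"utkebohmert and Hansen (\cite{Lut93}, \cite[1.6 and \S2.2]{Han20}). Hence, both $\fet(V)$ and $\fet(V\setminus A)$ are equivalent to $\fet(V\setminus H)$ by restriction.

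(2) Let $\iota:H\to V$ be the inclusion. It is a smooth pair of codimension $m$ over $V_0$. In characteristic $0$, cohomological purity for smooth pairs holds for coefficients of any order (\cite[2.1]{Ber95}, \cite[3.9.1]{Hub96}), so $\mathrm{R}\iota^!\bb{L}$ is concentrated in degree $2m$. Therefore $\rg_A(V,\bb{L})=\rg_A(H,\mathrm{R}\iota^!\bb{L})$ has no cohomology in degrees $<2m$. The same then holds for the homotopy fibre of $\psi^*-1$ on this complex, and the long exact sequence gives the claim.
\end{proof}

\section{A Contraction over a Supersingular Elliptic Curve}\label{sec:elliptic}

\begin{mypara}\label{para:curve}
For the rest of the article, we fix an elliptic curve $E_0$ over $\bb{F}_p$ with $p+1$ rational points. Such a curve exists for every $p$, and the square of its Frobenius endomorphism is $-p$. By Deuring's lifting theorem \cite{Deu41}, there are a finite extension $K\subseteq C$ of $\bb{Q}_p$, an elliptic curve $\ca{E}$ over $\ca{O}_K$ and an endomorphism $\varphi$ of $\ca{E}$, such that the special fibre of $(\ca{E},\varphi)$ is the base change of $E_0$ with its Frobenius endomorphism. Thus, $\varphi$ has degree $p$ and $\varphi^2=-p$. We fix a uniformizer $\varpi$ of $K$.

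Consider the universal vector extension (\cite[I.1]{MM74})
\begin{align}\label{eq:extension}
0\longrightarrow\bb{G}_a\longrightarrow\ca{G}\longrightarrow\ca{E}\longrightarrow0
\end{align}
over $\ca{O}_K$, and put $G=\ca{G}_K$ and $E=\ca{E}_K$. The class of the $\bb{G}_a$-torsor $G\to E$ in $H^1(E,\ca{O}_E)$ is non-zero. By functoriality, $\varphi$ lifts to an endomorphism $\psi$ of $\ca{G}$ with $\psi^2=-p$. It acts on $\bb{G}_a$ by a scalar $c\in\ca{O}_K$ with $c^2=-p$. In particular, $\psi:G\to G$ is finite \'etale of degree $p$.
\end{mypara}

\begin{mypara}
Zariski locally on $\ca{E}$, the torsor \eqref{eq:extension} has a fibre coordinate $y$, unique up to adding a regular function on the base. The compact subgroup $B=\widehat{\ca{G}}_\eta$ of $G^{\an}$ is given by $|y|\leq1$, and the condition $|y|<|c|^{-1}$ defines an open subgroup $B'\supseteq B$. In such coordinates, $\psi(x,y)=(\varphi(x),cy+b(x))$ with $|b|\leq1$. Hence,
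\begin{align}\label{eq:BB}
\psi(B')\subseteq B\subseteq B'.
\end{align}
\end{mypara}

\begin{mylem}\label{lem:limit}
For any geometric pair $(L,L^+)$, the map $\varprojlim_\psi\ca{G}(L^+)\to\varprojlim_\varphi\ca{E}(L^+)$ is bijective.
\end{mylem}
\begin{proof}
Since $L^+$ is local, the sequence $0\to L^+\to\ca{G}(L^+)\to\ca{E}(L^+)\to0$ is exact. Since $L^+$ is $c$-adically complete and separated, the endomorphism $(y_i)\mapsto(y_i-cy_{i+1})$ of $\prod_{i\geq0}L^+$ is bijective. So both $\varprojlim$ and $\varprojlim^1$ vanish for the system $(L^+,c)$.
\end{proof}

\begin{mypara}\label{para:theta}
We put $\wt{E}=\varprojlim_\varphi E_C^\diamond$. This is a torsor over $E_C^\diamond$ under the Tate module $\Lambda=T_pE_C$. By \ref{lem:limit} and \ref{para:diamond}.(3), the map $\varprojlim_\psi B_C^\diamond\to\wt{E}$ is an isomorphism. Its inverse followed by the projection is a homomorphism
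\begin{align}\label{eq:s}
s:\wt{E}\longrightarrow B_C^\diamond
\end{align}
over $E_C^\diamond$, with $s\circ\varphi=\psi\circ s$. It restricts to a continuous homomorphism $\theta:\Lambda\to\bb{G}_a(\ca{O}_C)=\ca{O}_C$ with $\theta\circ\varphi=c\theta$. This is Coleman's form of the Hodge-Tate map \cite{Col84}. We prove directly the one property that we need.
\end{mypara}

\begin{mylem}\label{lem:theta}
The map $\theta$ is injective. Consequently, $s$ is injective on $C$-points.
\end{mylem}
\begin{proof}
Suppose that $\theta=0$. Then $s$ factors through $\wt{E}/\Lambda=E_C^\diamond$ and gives a section of $G_C^\diamond\to E_C^\diamond$. The diamond functor is fully faithful on smooth rigid spaces over $C$ (\cite[10.2.3]{SW20}), so the $\bb{G}_a$-torsor $G_C^{\an}\to E_C^{\an}$ is trivial. By GAGA, this contradicts \ref{para:curve}. Thus, $\theta\neq0$.

Now $\bb{Z}_p[\varphi]\cong\bb{Z}_p[c]$ is a discrete valuation ring of rank $2$ over $\bb{Z}_p$, so $\Lambda$ is free of rank one over it. The map $\theta$ is linear over this ring and non-zero, and its target is torsion-free. Hence, it is injective. Finally, the kernel of $s$ on $C$-points lies in $\Lambda$.
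\end{proof}

\begin{myprop}\label{prop:elliptic}
There is an integer $a\geq1$ such that the open subgroup $V_E=\psi^a(B')$ of $G^{\an}$, together with $\psi$, is a contraction. Moreover,
\begin{align}\label{eq:VE}
\psi(V_E)\subseteq\psi^a(B)\subseteq V_E\subseteq B.
\end{align}
\end{myprop}
\begin{proof}
Let $\tau\in\ke(\psi)(C)$ lie in $\psi^i(B(C))$ for all $i$. Since $\psi$ has finite fibres, there is a compatible system of preimages of $\tau$ in $B(C)$. In other words, $\tau=s(e)$ for some $e\in\wt{E}(C)$. Then $s(\varphi(e))=\psi(\tau)=0$, so $\varphi(e)=0$ by \ref{lem:theta}. As $\varphi$ is an automorphism of $\wt{E}$, we get $e=0$ and $\tau=0$.

The group $\ke(\psi)(C)$ is finite, so by \eqref{eq:BB} it meets $\psi^a(B'(C))$ trivially for some $a\geq1$. Since $\psi$ is finite \'etale, $V_E=\psi^a(B')$ is an open subgroup, and $V_E(L)=\psi^a(B'(L))$ for any complete algebraically closed extension $L$ of $C$. The restriction of $\psi$ to $V_E$ is \'etale and injective on all such $L$-points. Hence, it is an open immersion. The inclusions \eqref{eq:VE} follow from \eqref{eq:BB}. As $\psi^a(B)$ is compact, they show that $\psi(V_E)$ is relatively compact in $V_E$.
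\end{proof}

\section{Tubes under a Lift of Frobenius}\label{sec:tube}
In this section, we fix an integer $n\geq1$ and a closed subscheme $Z$ of $\bb{P}^n_{\bb{F}_p}$.

\begin{mypara}\label{para:lattes}
We choose a Weierstrass equation of $\ca{E}$ reducing to a Weierstrass equation of $E_0$ over $\bb{F}_p$. Its $x$-coordinate defines a finite morphism
\begin{align*}
h:\ca{E}^n\longrightarrow(\bb{P}^1_{\ca{O}_K})^n\longrightarrow\mathrm{Sym}^n(\bb{P}^1_{\ca{O}_K})=\bb{P}^n_{\ca{O}_K},
\end{align*}
which is generically Galois with group $W=\{\pm1\}^n\rtimes\mathfrak{S}_n$. As its target is normal, it identifies $\bb{P}^n_{\ca{O}_K}$ with $\ca{E}^n/W$. The diagonal action of $\varphi$ commutes with $W$, and so descends to an endomorphism $\phi$ of $\bb{P}^n_{\ca{O}_K}$.

The special fibre of $h$ is surjective and defined over $\bb{F}_p$. Hence, $\phi$ reduces to $[x_0^p:\cdots:x_n^p]$ modulo $\varpi$. We can thus write $\phi=[\phi_0:\cdots:\phi_n]$, with forms $\phi_i\equiv x_i^p\bmod\varpi$ of degree $p$.
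\end{mypara}

\begin{mypara}
Let $f_1,\dots,f_l\in\bb{Z}_p[x_0,\dots,x_n]$ be homogeneous lifts of equations of $Z$. Then,
\begin{align}\label{eq:congruence}
f_j(\phi_0,\dots,\phi_n)\equiv f_j^p\bmod\varpi.
\end{align}
For a point $x$ of $\bb{P}^{n,\an}_K$, we put $\delta(x)=\max_j|f_j(x)|$, computed in homogeneous coordinates with $\max_i|x_i|=1$. We consider the compact analytic domain $T=\{\delta^2\leq|\varpi|\}$ and the open subset $T^\circ=\{\delta^2<|\varpi|\}$. By \eqref{eq:congruence},
\begin{align}\label{eq:tube}
\phi(T)\subseteq\{\delta\leq|\varpi|\}\subseteq T^\circ\subseteq T.
\end{align}
\end{mypara}

\begin{myprop}[{cf. \cite[\S8]{Sch12}, \cite[\S3]{Xie18}}]\label{prop:tilt}
There is an isomorphism $\varprojlim_\phi T_C^\diamond\cong(Z_{C^\flat}^{\an})^\diamond$ under which $\phi$ corresponds to $\fr$.
\end{myprop}
\begin{proof}
The space $\bb{P}^{n,\an}_C$ is covered by the $n+1$ standard closed polydiscs, and each of them is its own preimage under $\phi$. On such a polydisc, with coordinates $t=(t_1,\dots,t_n)$, we have $\phi(t)=t^p+\varpi\gamma(t)$ with $\gamma\in\ca{O}_K\langle t\rangle^n$.

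Let $(R,R^+)$ be a perfectoid pair over $(C,\ca{O}_C)$. If $t,t'\in(R^+)^n$ are congruent modulo $\varpi^e$ with $e\geq1$, then $\phi(t)$ and $\phi(t')$ are congruent modulo $\varpi^{e+1}$. It follows that the reduction map
\begin{align}\label{eq:tilt}
\varprojlim_\phi\,(R^+)^n\longrightarrow\varprojlim_{t\mapsto t^p}(R^+/\varpi)^n=(R^{\flat+})^n
\end{align}
is bijective. Indeed, given arbitrary lifts $u^{(i)}\in(R^+)^n$ of the components of an element of the target, its unique preimage has components $t^{(i)}=\lim_j\phi^j(u^{(i+j)})$. The bijection \eqref{eq:tilt} is functorial in $(R,R^+)$, is compatible with changes of chart, and carries $\phi$ to the $p$-th power map on coordinates.

Let $(t^{(i)})$ have image $t^\flat$. By \eqref{eq:tube}, all $t^{(i)}$ factor through $T_C$ if and only if $f_j(t^{(i)})\in\varpi R^+$ for all $i$ and $j$. This says exactly that $f_j(t^\flat)=0$ in $R^{\flat+}$ for all $j$, that is, $t^\flat$ factors through $Z$.
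\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
A projective scheme over a finite field of characteristic $p$ is projective over $\bb{F}_p$. So \ref{thm:intro-main} follows from the next statement, in which $K$ is the field chosen in \ref{para:curve}.

\begin{mythm}\label{thm:main}
Let $n\geq1$ and $m\geq2$, and let $Z$ be a connected closed subscheme of $\bb{P}^n_{\bb{F}_p}$. Then, there exist a geometrically connected proper rigid space $Y$ over $K$ of dimension $2n+m$ with quotient singularities, and a resolution $X\to Y$, such that
\begin{enumerate}
\item $\fet(X_C)\cong\fet(Y_C)\cong\fet(Z)$, and thus $\pi_1(X_C)\cong\pi_1(Y_C)\cong\pi_1(Z)$;
\item for any local system $\bb{L}$ on $Z$, regarded also as a local system on $Y_C$, there is an isomorphism $H^i(Z,\bb{L})\cong H^i(Y_C,\bb{L})$ for $i\leq2m-2$, functorial in $\bb{L}$.
\end{enumerate}
\end{mythm}
\begin{proof}
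The scheme $\ca{G}^n$ is quasi-projective over $\ca{O}_K$, so we can form $\ca{N}=\ca{G}^n/W$. We put $N=\ca{N}_K$, and denote by $q:\ca{G}^n\to\ca{N}$ and $g:\ca{N}\to\ca{E}^n/W=\bb{P}^n_{\ca{O}_K}$ the natural maps. The diagonal action of $\psi$ descends to $\ca{N}$, and $g\circ\psi=\phi\circ g$. With $V_E$ and $a$ as in \ref{prop:elliptic}, we define
\begin{align*}
V_0&=q(V_E^n)\cap g^{-1}(T^\circ), & V&=V_0\times\bb{D}^m,\\
U_0&=\widehat{\ca{N}}_\eta\cap g^{-1}(T), & U&=U_0\times\bb{B}^m.
\end{align*}
We let $\psi$ act on the last $m$ coordinates by multiplication by $p$. The space $U$ is compact. Since $q$ is finite, $q^{-1}(\widehat{\ca{N}}_\eta)=B^n$. Hence, by \eqref{eq:VE} and \eqref{eq:tube}, both $U$ and $V$ are $\psi$-stable, and
\begin{align}\label{eq:UV}
\psi^a(U)\subseteq V\subseteq U.
\end{align}

\begin{mylem}\label{lem:main-1}
The subset $V_0$ is open in $N^{\an}$, and $(V_0,\psi)$ is a contraction.
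\end{mylem}
\begin{proof}
Since $V_E$ is a subgroup, $V'=V_E^n\cap(g\circ q)^{-1}(T^\circ)$ is a $W$-stable open subset of $(G^n)^{\an}$. So $V_0=V'/W$ is open in $N^{\an}$. By \ref{prop:elliptic}, $\psi$ is a $W$-equivariant isomorphism from $V'$ onto a $W$-stable open subset of $V'$. Passing to quotients, we see that $\psi:V_0\to V_0$ is an open immersion. Its image lies in $q(\psi^a(B)^n)\cap g^{-1}(\{\delta\leq|\varpi|\})$, which is a compact subset of $V_0$.
\end{proof}

We define $Y=\orb(V,\psi)$. By \ref{prop:orbit}, it is proper and locally isomorphic to open subspaces of $(N\times\bb{A}^m)^{\an}$.

\begin{mylem}\label{lem:main-2}
There is an equivalence $\fet(Z)\cong\fet(V_C,\psi)$, under which $\rg(Z,\bb{L})\cong\rg(V_C,\psi;\bb{L})$.
\end{mylem}
\begin{proof}
We claim that $g$ induces an isomorphism
\begin{align}\label{eq:limits}
\varprojlim_\psi U_C^\diamond\longrightarrow\varprojlim_\phi T_C^\diamond.
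\end{align}
By \ref{para:diamond}.(3), it suffices to check this on points with values in a geometric pair $(L,L^+)$. The factor $\bb{B}^m$ contributes $\varprojlim_p(L^+)^m=0$. As $U_0$ is the preimage of $T$ in $\widehat{\ca{N}}_\eta$, it remains to see that $\varprojlim_\psi\ca{N}(L^+)\to\varprojlim_\phi\bb{P}^n(L^+)$ is bijective.

Since $L$ is algebraically closed and $q$ and $h$ are finite, the valuative criterion gives $\ca{N}(L^+)=\ca{G}(L^+)^n/W$ and $\bb{P}^n(L^+)=\ca{E}(L^+)^n/W$. Taking orbits under a finite group commutes with sequential inverse limits, because an inverse limit of non-empty finite sets is non-empty. So the claim follows from \ref{lem:limit}.

Combining \eqref{eq:limits} with \ref{prop:tilt}, we obtain equivariant morphisms
\begin{align*}
V_C^\diamond\longrightarrow U_C^\diamond\longleftarrow\varprojlim_\psi U_C^\diamond\cong(Z_{C^\flat}^{\an})^\diamond,
\end{align*}
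where $\psi$ acts on the last term by $\fr$. The first arrow is a $\psi$-equivalence by \eqref{eq:UV} and \ref{lem:shift}.(1), and so is the second by \ref{lem:shift}.(2). We conclude by \ref{lem:drinfeld}.
\end{proof}

We now resolve the singularities. Let $f:M\to N$ be the functorial resolution, which is projective and commutes with \'etale base change (\cite[3.36]{Kol07}). Let $N'\subseteq N$ be the Zariski open subset on which $\psi$ is \'etale. By \ref{lem:main-1}, it contains every rigid point of $V_0$, so that $V_0\subseteq N'^{\an}$. Functoriality gives a Cartesian square
\begin{align}\label{diam:resolution}
\xymatrix{
f^{-1}(N')\ar[r]^-{\psi}\ar[d]&M\ar[d]^-{f}\\
N'\ar[r]^-{\psi}&N.
}
\end{align}
Since $f$ is proper, it follows that $(f^{-1}(V_0),\psi)$ is a smooth contraction. We write $f$ also for $f\times\id_{\bb{A}^m}$, and put $\wt{V}=f^{-1}(V)=f^{-1}(V_0)\times\bb{D}^m$. By \eqref{diam:resolution}, the attractor $\wt{A}$ of $\wt{V}$ is the preimage of the attractor $A$ of $V$. So $X=\orb(\wt{V},\psi)$ is smooth and proper, and $f$ induces a resolution $X\to Y$.

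\begin{mylem}\label{lem:main-3}
For any open subspace $O$ of $(N\times\bb{A}^m)_C^{\an}$, the functor $\fet(O)\to\fet(f^{-1}(O))$ is an equivalence.
\end{mylem}
\begin{proof}
The geometric fibres of $f$ are connected, as $N$ is normal. The fibres of a resolution of a complex variety with quotient singularities are simply connected (\cite[7.8]{Kol93}). Since $C\cong\bb{C}$ as a field, the fibres of $f$ over $C$-points have no non-trivial connected coverings.

By glueing, we may replace $O$ by a strictly affinoid domain, with algebra $R$, lying in the analytification of an affine open subscheme. Let $M_R\to\mathrm{Spec}(R)$ be the base change of $f$. By relative GAGA, we must show that $\fet(\mathrm{Spec}(R))\to\fet(M_R)$ is an equivalence. This functor is fully faithful, even after \'etale base change, because $M_R\to\mathrm{Spec}(R)$ is proper with geometrically connected fibres.

A covering of $M_R$ is split on each closed fibre. By proper base change for coverings (\cite[0A48]{Stacks}), it is split over an \'etale neighbourhood of each closed point of $\mathrm{Spec}(R)$. These neighbourhoods cover $\mathrm{Spec}(R)$. By full faithfulness and \'etale descent, the covering comes from $\mathrm{Spec}(R)$.
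\end{proof}

Consider the following square of pullback functors, all of which commute with $\psi^*$.
\begin{align*}
\xymatrix{
\fet(V_C)\ar[r]\ar[d]&\fet((V\setminus A)_C)\ar[d]\\
\fet(\wt{V}_C)\ar[r]&\fet((\wt{V}\setminus\wt{A})_C)
}
\end{align*}
The vertical functors are equivalences by \ref{lem:main-3}, and so is the bottom one by \ref{prop:purity}.(1). Hence, all four are equivalences, and they induce equivalences between the categories of coverings fixed by $\psi$. Together with \ref{prop:orbit} and \ref{lem:main-2}, this gives
\begin{align*}
\fet(X_C)\cong\fet(Y_C)\cong\fet(V_C,\psi)\cong\fet(Z).
\end{align*}
In particular, $X_C$ and $Y_C$ are connected, and (1) holds. For $i\leq2m-2$, we have
\begin{align*}
H^i(Z,\bb{L})\cong H^i(V_C,\psi;\bb{L})\cong H^i((V\setminus A)_C,\psi;\bb{L})\cong H^i(Y_C,\bb{L})
\end{align*}
by \ref{lem:main-2}, \ref{prop:purity}.(2) and \ref{prop:orbit} respectively. This proves (2).
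\end{proof}

\section{A \texorpdfstring{$p$}{p}-adic Analogue of Inoue's Surfaces}\label{sec:surface}
In this section, we study the smooth proper surface $S=\orb(V_E,\psi)_C$ given by \ref{prop:elliptic} and \ref{prop:orbit}. Purity does not apply here, and the complement of the attractor has many coverings that do not extend. We work over $C$ and identify analytic spaces with their diamonds.

\begin{mypara}
We put $F=\bb{Q}_p(c)\subseteq C$, and let $\ca{H}=\bb{A}^{1,\an}_C\setminus F$ be Drinfeld's upper half plane. We rescale the coordinate of $\bb{G}_a\subseteq G_C$ so that $\theta(\Lambda)=\ca{O}_F$. Since $\varphi$ is invertible on $\wt{E}$, the inverse of $\theta$ extends to a homomorphism $\lambda:F\to\wt{E}$ with $\lambda(cv)=\varphi(\lambda(v))$. The locally profinite group $P=F\rtimes c^{\bb{Z}}$ acts on $\wt{E}\times\bb{A}^1$ by
\begin{align*}
v\cdot(e,y)=(e-\lambda(v),y+v)\quad\text{for }v\in F,
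\end{align*}
while the generator of $c^{\bb{Z}}$ acts by $(e,y)\mapsto(\varphi(e),cy)$. The induced action on $\ca{H}$ is free. The next lemma should be compared with Inoue's surfaces $(\bb{C}\times\bb{H})/(\bb{Z}^3\rtimes\bb{Z})$ in \cite{Ino74}.
\end{mypara}

\begin{mylem}\label{lem:uniformization}
We have $S=(\wt{E}\times\ca{H})/P$.
\end{mylem}
\begin{proof}
The map $s$ of \eqref{eq:s} trivializes the pullback of $G_C$ to $\wt{E}$. Hence, $(e,y)\mapsto s(e)+y$ is an $\ca{O}_F$-torsor $\wt{E}\times\bb{A}^1\to G_C^{\an}$, which carries the generator of $c^{\bb{Z}}$ to $\psi$. The preimage of $B'_C$ is $\wt{E}\times D$ for an open disc $D$ centred at $0$. So for large $i$,
\begin{align*}
\psi^i(B'_C)=(\wt{E}\times(\ca{O}_F+c^iD))/\ca{O}_F=(\wt{E}\times(F+c^iD))/F.
\end{align*}
The last term makes sense for all $i\in\bb{Z}$. These open subsets of $(\wt{E}\times\bb{A}^1)/F$ are shifted by $c^{\bb{Z}}$, they exhaust it, and their intersection is $(\wt{E}\times F)/F$. Hence, the basin is $(\wt{E}\times\bb{A}^1)/F$, and the complement of the attractor is $(\wt{E}\times\ca{H})/F$.
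\end{proof}

\begin{mylem}\label{lem:fibration}
The surface $S$ is connected, and there is an exact sequence
\begin{align*}
1\longrightarrow\prod_{\ell\neq p}T_\ell E_C\longrightarrow\pi_1(S)\longrightarrow\pi_1(\ca{H}/P)\longrightarrow1.
\end{align*}
\end{mylem}
\begin{proof}
By \ref{para:diamond}.(2), the first group is $\pi_1(\wt{E})$. For a connected affinoid domain $H\subseteq\ca{H}$, GAGA, the K\"unneth formula \cite[X.1.7]{SGA1} and \ref{para:diamond}.(2) show that $\wt{E}\times H$ is connected with fundamental group $\pi_1(\wt{E})\times\pi_1(H)$. Since $\ca{H}$ is an increasing union of such domains, $\wt{E}\times\ca{H}$ is connected, and we obtain two facts.
\begin{enumerate}
\item Pullback of coverings from $\ca{H}$ to $\wt{E}\times\ca{H}$ is fully faithful. By \ref{para:diamond}.(2), this remains true after taking the product with a locally profinite set.
\item Any covering of $\wt{E}\times\ca{H}$ has a largest open and closed part which is pulled back from $\ca{H}$. Over a fibre $\wt{E}\times\{y\}$, with $y\in\ca{H}(C)$, this part is the union of the sections.
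\end{enumerate}
By (1), $\fet(\ca{H}/P)\to\fet(S)$ is fully faithful, which gives the surjectivity.

Let $S'$ be a connected covering of $S$ having a section over a fibre. The part defined in (2) of its pullback to $\wt{E}\times\ca{H}$ is non-empty and $P$-stable, so it is everything. By (1), the $P$-action then descends to the corresponding covering of $\ca{H}$. Thus, $S'$ comes from $\ca{H}/P$. This is exactness in the middle (\cite[V.6]{SGA1}).

Finally, let $d$ be prime to $p$. The map $(e,y)\mapsto(de,dy)$ is equivariant for the automorphism of $P$ induced by $v\mapsto dv$. So it induces a covering $S\to S$, which restricts to $[d]:\wt{E}\to\wt{E}$ over a fibre. Such coverings of $\wt{E}$ are cofinal, whence the injectivity.
\end{proof}

\begin{mythm}\label{thm:surface}
Let $Q$ be the quaternion division algebra over $F$, and let $Q^1$ be its group of elements of reduced norm $1$. Then, the quotient $\pi_1(\ca{H}/P)$ of $\pi_1(S)$ in {\rm\ref{lem:fibration}} lies in an exact sequence
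\begin{align}\label{eq:surface}
1\longrightarrow\mathrm{Gal}_{\bb{F}_{p^2}((t))}\longrightarrow\pi_1(\ca{H}/P)\longrightarrow\overline{J}\longrightarrow1,
\end{align}
where $\overline{J}$ contains $Q^1$ with index $2$. The group $\pi_1(S)$ is prosolvable, and it is not the profinite completion of any finitely generated group.
\end{mythm}
\begin{proof}
We use the Fargues-Fontaine curve of $F$. Let $\ca{D}$ be the space of non-zero sections of $\ca{O}(\frac12)$, over $\mathrm{Spd}(C)$. By \cite[II.3.12]{FS21}, $\ca{H}/F$ is $F^\times$-equivariantly the space of non-split extensions of $\ca{O}(1)$ by $\ca{O}$. Moreover, sending a section $\sigma$ to the class of
\begin{align*}
0\longrightarrow\ca{O}\stackrel{\sigma}{\longrightarrow}\ca{O}(\tfrac12)\xrightarrow{\ \sigma\wedge\ }\det\ca{O}(\tfrac12)\cong\ca{O}(1)\longrightarrow0
\end{align*}
defines a $Q^1$-torsor $\ca{D}\to\ca{H}/F$. Replacing $\sigma$ by $u\sigma$ with $u\in Q^\times$ multiplies this class by $\mathrm{Nrd}(u)^{-1}$. So $\ca{D}\to\ca{H}/P$ is a torsor under $J=\mathrm{Nrd}^{-1}(c^{\bb{Z}})$. The central element $c\in Q^\times$ has reduced norm $c^2$. Hence, $\overline{J}=J/c^{\bb{Z}}$ is a profinite group containing $Q^1$ with index $2$, and $\ca{D}/c^{\bb{Z}}\to\ca{H}/P$ is a $\overline{J}$-torsor.

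The sections of $\ca{O}(\frac12)$ form the universal cover of the Lubin-Tate group of the unramified quadratic extension of $F$, with uniformizer $c$ (\cite[II.2.2]{FS21}). Thus, $\ca{D}$ is the punctured perfectoid open unit disc over $C^\flat$, with a coordinate $t$ on which $c$ acts by $t\mapsto t^{p^2}$. In particular, $\ca{D}/c^{\bb{Z}}$ is connected and qcqs. Composing with the absolute Frobenius as in \ref{lem:drinfeld}, we see that its coverings are those of the Fargues-Fontaine curve attached to $\bb{F}_{p^2}((t))$ and $C^\flat$. These all come from the field $\bb{F}_{p^2}((t))$ (\cite[8.6.1]{FF18}, cf. \cite{Wei17}), so $\pi_1(\ca{D}/c^{\bb{Z}})$ is its absolute Galois group. Applying \ref{para:diamond}.(2) to the finite quotients of the $\overline{J}$-torsor, we obtain \eqref{eq:surface}.

The Galois group of a local field and the group $Q^1$ are prosolvable, and hence so is $\pi_1(S)$. Suppose that $\pi_1(S)$ is the profinite completion of a finitely generated group $\Gamma$. Let $\Gamma'$ be the image of $\Gamma$ under the adjoint representation $\overline{J}\to\mathrm{GL}_3(F)$. By Malcev's theorem, $\Gamma'$ embeds in a product of groups $\mathrm{GL}_3(k_i)$, with $k_i$ finite fields. Its image in each factor is solvable, and by Zassenhaus' theorem the derived lengths of these images are bounded (see \cite[Chapters 3 and 4]{Weh73}). So $\Gamma'$ is solvable. But its closure contains $Q^1/\{\pm1\}$, which is not solvable, a contradiction.
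\end{proof}

\end{document}
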